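\documentclass[11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}

\newcommand{\mA}{{\mathcal A}}
\newcommand{\mH}{{\mathcal H}}
\newcommand{\mM}{{\mathcal M}}
\newcommand{\mT}{{\mathcal T}}
\newcommand{\mC}{\mathbb C}
\newcommand{\mR}{\mathbb R}
\newcommand{\mZ}{\mathbb Z}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\newcommand{\Ord}{{\rm Ord}}
\def\res{\mathop{\hbox{Res}}\limits}
\def\beq{\begin{equation}}
\def\eq{\end{equation}}
\def\p{\partial}

\newtheorem{predl}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theor}{Theorem}
\newenvironment{proof}{\par\noindent{\bf Proof.}}{\hfill$\scriptstyle\blacksquare$\medskip}

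\begin{document}

\begin{center}
{\Large{\bf Exact real-time dynamics of the Haldane-Shastry}}

\vspace{3mm}

{\Large{\bf long-range spin chain}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\vspace{5mm}

\begin{abstract}
We solve the Heisenberg equations of motion for the infinite ${\rm gl}_M$ Haldane-Shastry chain. For every $M$ and all times, the evolved spin is written as a norm convergent sum of cyclic permutations, with coefficients given by determinants built from Fresnel integrals. It follows that the magnetization profile of any classical initial configuration evolves exactly as for free particles. We find the infinite temperature dynamical structure factors in closed form, for all momenta, frequencies and chemical potentials. The longitudinal one is flat in frequency, and the transverse one is a beta density whose edge exponents are plus and minus the magnetization. Two further results hold in every state, hence at every temperature. The spin spectral weight vanishes for $|\om|>q(2\pi-q)/2$, as was observed numerically by Fabricius, L\"ow and Stolze. Commutators of spins obey a linear light cone with the sharp velocity $\pi$. The solution also describes the thermodynamic limit of the non-relativistic elliptic XYZ long-range chain at fixed modulus.
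\end{abstract}

\section{Introduction: long-range spin chains and their time evolution}

\subsection{The models}
The subject of this paper is the infinite Haldane-Shastry chain \cite{Ha,Sh}
\beq\label{ham}
 H=\sum_{j<k}\frac{P_{jk}}{(j-k)^2}\,,\qquad j,k\in\mZ\,,
\eq
where every site carries a copy of $\mC^M$ and $P_{jk}$ exchanges two copies. A magnon with momentum $q$ has energy $-\ve(q)$ relative to the polarized state, where $\ve$ is $2\pi$-periodic and
\beq\label{eps}
 \ve(q)=\sum_{n\neq0}\frac{1-e^{\imath qn}}{n^2}=\frac{q(2\pi-q)}{2}\,,\qquad 0\leq q\leq 2\pi\,.
\eq
On a ring of $N$ sites the interaction $1/x^2$ has several integrable completions. Besides the original trigonometric one, these are the elliptic chain of Inozemtsev \cite{Ino} and the anisotropic XXZ and XYZ chains of Sechin and Zotov \cite{SeZ}. Matushko and Zotov \cite{MZ} obtained the latter as non-relativistic limits of a q-deformed elliptic chain, for which they constructed commuting Hamiltonians. At fixed elliptic modulus all these non-relativistic interactions tend to (\ref{ham}) as $N\to\infty$, see Section \ref{sect7}.

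The stationary theory of such models is well developed. It includes commuting charges \cite{MZ,Ch,KL} and, for the Haldane-Shastry chain, the Yangian symmetry and the spectrum \cite{HHTBP,BGHP}, as well as norms and overlaps \cite{JLM}.

\subsection{Dynamical correlation functions}
Much less is known about the motion of spins. Haldane and Zirnbauer \cite{HZ} found the dynamical structure factor in the ground state. Later work treated a magnetic field \cite{TH} and higher rank \cite{YSAK}, again at zero temperature. At positive temperature there are approximate form factor expansions \cite{Pe} and numerical data. In particular, Fabricius, L\"ow and Stolze \cite{FLS}, extending observations of Talstra, found on a ring of 16 sites that the structure factor vanishes for $|\om|>\ve(q)$ at every temperature. Bulchandani and Ha \cite{BH} proposed a hydrodynamic theory, valid on large scales. It predicts that a weak domain wall at infinite temperature spreads into a linear profile.

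Closed formulae for correlation functions at all times and distances in a state of positive entropy are familiar for chains equivalent to free fermions, such as the XX chain \cite{Nie}. To our knowledge, no such formula has been available for an infinite ${\rm SU}(2)$-invariant spin 1/2 chain.

Even the speed of propagation in (\ref{ham}) is not controlled by general theory. For interactions $1/x^\al$ in one dimension, a linear Lieb-Robinson light cone is guaranteed for $\al>3$ and can fail for $\al<3$ \cite{KS,Tr}.

\subsection{Purpose and plan of the paper}

\paragraph{Purpose of the paper} is to compute the operator $a^{(m)}(t)=e^{\imath tH}a^{(m)}e^{-\imath tH}$, where $a^{(m)}$ is an arbitrary matrix $a\in{\rm Mat}_M$ placed at the site $m$. The answer uses the one-magnon propagator and a scalar matrix made from it:
\beq\label{KG}
 K_t(n)=\int_0^{2\pi}\frac{dk}{2\pi}\,e^{\imath kn-\imath t\ve(k)}\,,\qquad
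 G_{jk}(u)=\sum_{n\in\mZ}\frac{K_t(j-n)\,\overline{K_t(k-n)}}{u-n}\,.
\eq
Note that $K_t(-n)=K_t(n)$. A {\em path} is a sequence $\ga=(j_0,\dots,j_r)$ of distinct integers, and its length is $|\ga|=r\geq0$. We write $G_\ga$ for the principal submatrix of $G$ on the sites of $\ga$. We prove that
\beq\label{main}
 a^{(m)}(t)=\sum_{r\geq0}(\imath t)^r\sum_{\ga=(j_0,\dots,j_r)}
 \Big(\res_{u=m}\det G_\ga(u)\Big)\,
 \frac{a^{(j_0)}P_{j_0j_1}P_{j_1j_2}\cdots P_{j_{r-1}j_r}}{(j_1-j_0)(j_2-j_1)\cdots(j_r-j_{r-1})}\,.
\eq
The series converges absolutely in operator norm for every real $t$. Only single cycles occur in it, and its coefficients do not depend on $M$.

Expectation values of (\ref{main}) can often be summed. For example, let $M=2$ and take the infinite temperature state with $\langle\sigma_3\rangle=\mu$. Then for all $q$ and $t$
\beq\label{intro}
\begin{aligned}
 \sum_m e^{-\imath qm}\Big(\langle\sigma_3^{(m)}(t)\,\sigma_3^{(0)}\rangle-\mu^2\Big)&=(1-\mu^2)\,\frac{\sin(t\ve(q))}{t\ve(q)}\,,\\
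 \sum_m e^{-\imath qm}\langle\sigma_+^{(m)}(t)\,\sigma_-^{(0)}\rangle&=\frac{1+\mu}{2}\,e^{-\imath t\ve(q)}\,{}_1F_1\big(1+\mu;2;2\imath t\ve(q)\big)\,,
\end{aligned}
\eq
where $\sigma_+=e_{12}$ and $\sigma_-=e_{21}$. We also prove the frequency cutoff of \cite{FLS} for the infinite chain, as an operator identity, and obtain a sharp linear light cone. Full statements are collected in the Conclusion.

The derivation relies on several known ideas. The quantum Lax pair goes back to \cite{Ino}, and the use of vanishing row and column sums of its second matrix to \cite{SS}. The matrix $X+tL$ comes from the projection method for classical Calogero particles \cite{OP}. A related resolvent formula for the classical continuum model, the half-wave maps equation, is due to G\'erard and Lenzmann \cite{GL}. Our loop identity (\ref{I2}) is a rational degeneration of the higher unitarity identities of Zotov \cite{Z}. Those are tied to the conjecture in \cite{LOZ} that powers of an $R$-matrix valued Lax matrix have scalar diagonal blocks. The step taken here is to invert the whole noncommutative matrix $u-X-tL$ and to read off the evolved spins from its residues.

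{\bf Plan of the paper.} Section \ref{sect2} fixes notation and recalls the Lax pair. In Section \ref{sect3} formula (\ref{main}) is reduced to rational identities, which are proved in Section \ref{sect4}. Correlation functions are computed in Section \ref{sect5}. Section \ref{sect6} contains the frequency cutoff and the light cone. The limit from trigonometric and elliptic rings is taken in Section \ref{sect7}. Two estimates and the evaluation of a Fredholm determinant are placed in the Appendix.

\section{The infinite chain and its Lax pair}\label{sect2}

\subsection{Observables and dynamics}
Let $\mA$ be the norm closure of the algebra of operators acting on finitely many sites. For such a local operator $A$ put $\delta A=\imath[H,A]$. We use the standard existence theorem \cite[Theorem 6.2.4]{BR}. For a Hermitian two-body interaction with $\sup_j\sum_k\|h_{jk}\|<\infty$, it states that the finite volume evolutions converge in norm to a strongly continuous group of automorphisms $A\mapsto A(t)$ of $\mA$. Its generator is the closure of $\delta$, and local operators are analytic elements.

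The normalized trace $\Tr$ on $\mA$ is faithful and invariant under this group. We realize $\mA$ on the GNS Hilbert space $\mH$ of $\Tr$, where the evolution is implemented by unitary operators. Matrices $B=(B_{jk})_{j,k\in\mZ}$ with entries in $\mA$ act on $\ell^2(\mZ)\otimes\mH$. The entrywise evolution $B\mapsto B(t)$ is then a unitary conjugation.

\subsection{Lax pair}
Introduce $X_{jk}=j\,\delta_{jk}$, $\hat a_{jk}=a^{(j)}\delta_{jk}$ and, for $j\neq k$,
\beq\label{LM}
 Y_{jk}=\frac{\imath}{k-j}\,,\qquad L_{jk}=Y_{jk}P_{jk}\,,\qquad \mM_{jk}=\frac{P_{jk}}{(j-k)^2}\,,
\eq
with $Y_{jj}=L_{jj}=0$ and $\mM_{jj}=-\sum_{k\neq j}\mM_{jk}$. Thus $Y$ is the matrix $L$ for $M=1$. In the representation $f_j=\int_0^{2\pi}e^{\imath kj}f(k)\,dk/2\pi$ we have
\beq\label{four}
 X=\imath\p_k\ \ \hbox{(periodic boundary conditions)}\,,\qquad Y=k-\pi\,,
\eq
so that $\|Y\|=\pi$. The following relations hold entrywise:
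\beq\label{lax}
 \sum_j\mM_{jk}=0\,,\qquad \imath[\mM,X]=L\,,\qquad \delta\hat a+\imath[\mM,\hat a]=0\,,\qquad \delta L+\imath[\mM,L]=0\,.
\eq
The first two are immediate, and the third follows from $P_{jk}a^{(k)}=a^{(j)}P_{jk}$. In the last one the diagonal entry is proportional to $\sum_{l\neq j}(j-l)^{-3}=0$. In the entry $j\neq k$ the terms involving only the sites $j,k$ cancel. A third site $l$ contributes, with $x=j-l$ and $y=l-k$,
\beq
 \frac1{x+y}\Big(\frac{P_{lk}P_{jk}}{y^2}-\frac{P_{jk}P_{jl}}{x^2}\Big)+\Big(\frac1{x^2y}-\frac1{xy^2}\Big)P_{jl}P_{lk}\,.
\eq
This vanishes because $P_{lk}P_{jk}=P_{jk}P_{jl}=P_{jl}P_{lk}$.

\section{Solution of the Heisenberg equations}\label{sect3}

For a path $\ga=(j_0,\dots,j_r)$ set
\beq
 P_\ga=P_{j_0j_1}\cdots P_{j_{r-1}j_r}\,,\qquad Y_\ga=Y_{j_0j_1}\cdots Y_{j_{r-1}j_r}\,,\qquad L_\ga=Y_\ga P_\ga\,,
\eq
with empty products equal to $1$. The operator $P_\ga$ is the cycle $j_0\to j_1\to\dots\to j_r\to j_0$. In particular, it is unchanged by cyclic rotations of $\ga$, and
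\beq\label{move}
 a^{(j_0)}P_\ga=P_\ga\, a^{(j_r)}\,.
\eq
The set of sites of a path is denoted by the same letter, and $\Ord(S)$ is the set of paths whose set of sites is $S$. We need two identities, proved in Section \ref{sect4}. The first is
\beq\label{I1}
 \sum_{\ga\in\Ord(S)}L_\ga=0\,,\qquad |S|\geq2\,.
\eq
The second, for $j\notin S$, is
\beq\label{I2}
 \sum_{(l_1,\dots,l_n)\in\Ord(S)}L_{jl_1}L_{l_1l_2}\cdots L_{l_nj}=Z_j(S):=
 \begin{cases}(j-l)^{-2}\,,&S=\{l\}\,,\\ 0\,,&|S|\geq2\,.\end{cases}
\eq
They hold for every $M$, and therefore also with $Y$ in place of $L$.

\subsection{Inverse of the Lax matrix on a finite set}
Let $\La\subset\mZ$ be finite and let $p={\rm diag}(p_j)$ be a numerical matrix. For $S\subset\La$ denote $\Delta(S)=\det(p-tY)_S$, with $\Delta(\emptyset)=1$. Expanding a determinant according to the cycle through $j\notin T$ gives
\beq\label{rec}
 \Delta(T\cup\{j\})=p_j\Delta(T)-\sum_{\emptyset\neq S\subset T}t^{|S|+1}Z_j(S)\,\Delta(T\setminus S)\,.
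\eq
For commuting entries the adjugate matrix has a classical expansion over paths. Let us try the same expression for $L$:
\beq\label{adj}
 B_{jk}=\sum_{\ga\subset\La,\ \ga:\,j\to k}t^{|\ga|}L_\ga\,\Delta(\La\setminus\ga)\,.
\eq
We compute $p_jB_{jk}-t\sum_{l\neq j}L_{jl}B_{lk}$. The paths $\ga':l\to k$ entering the second term are of two kinds.

If $\ga'$ visits $j$, then $\ga'=(l_1,\dots,l_n,\ga)$, where $\ga$ goes from $j$ to $k$ and $S=\{l_1,\dots,l_n\}\subset\La\setminus\ga$. By (\ref{I2}) the sum over orderings of $S$ equals $t^{|S|+1}Z_j(S)\,t^{|\ga|}L_\ga\,\Delta(\La\setminus(\ga\cup S))$. By (\ref{rec}), subtracting all these terms from $p_jB_{jk}$ leaves
\beq\label{left}
 \sum_{\ga:\,j\to k}t^{|\ga|}L_\ga\,\Delta\big((\La\setminus\ga)\cup\{j\}\big)\,.
\eq
If $\ga'$ avoids $j$, then $j\neq k$ and $\ga=(j,\ga')$ runs over all paths from $j$ to $k$. These terms cancel (\ref{left}). For $j=k$ there are no such terms, and (\ref{left}) equals $\Delta(\La)$. Hence $(p-tL)_\La B=\Delta(\La)\cdot1$.

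Take $p_j=u$ and $t=1$. We see that every eigenvalue of the Hermitian operator $L_\La$ is an eigenvalue of $Y_\La$, so $\|L_\La\|\leq\pi$ for all $\La$. Finally, Jacobi's theorem on complementary minors identifies $\Delta(\La\setminus\ga)/\Delta(\La)$ with a minor of the inverse matrix. We have obtained

\begin{predl}\label{pfin}
The matrix $L$ is a bounded self-adjoint operator, and $\|L\|\leq\pi$. If $G^\La=\big((p-tY)_\La\big)^{-1}$ exists, then so does $R^\La=\big((p-tL)_\La\big)^{-1}$, and
\beq\label{Rfin}
 R^\La_{jk}=\sum_{\ga\subset\La,\ \ga:\,j\to k}t^{|\ga|}L_\ga\det G^\La_\ga\,.
\eq
\end{predl}

\subsection{Projection method for quantum spins}
The norms $\|\mM_{jk}\|$ are bounded by a summable function of $j-k$. So $\mM$ is bounded and self-adjoint, and by translation invariance $\mM(t)$ is norm continuous. Define a unitary matrix $\Psi(t)$ by
\beq\label{Psi}
 \dot\Psi=\imath\,\Psi\,\mM(t)\,,\qquad\Psi(0)=1\,.
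\eq
The Dyson series shows that $\Psi_{jk}\in\mA$ and that $\|\Psi_{jk}\|$ is again bounded by a summable function of $j-k$. Together with the first relation in (\ref{lax}) it gives
\beq\label{sum}
 \sum_j\Psi_{jm}=1\,.
\eq
For $B=L$ and $B=\hat a$, relations (\ref{lax}) integrate to $B(t)=B-\imath\int_0^t[\mM(s),B(s)]\,ds$. This is an equality of bounded operators by Proposition \ref{pfin}. Therefore $\Psi B(t)\Psi^*$ is constant:
\beq\label{cons}
 \Psi L(t)\Psi^*=L\,,\qquad \Psi_{jm}\,a^{(m)}(t)=a^{(j)}\,\Psi_{jm}\,.
\eq
Next, $X\mM(t)=\mM(t)X+\imath L(t)$ on finitely supported vectors. Hence $\mM(t)$ is a continuous family of bounded operators on the domain of $X$ with its graph norm. The Dyson series for $\Psi$ and $\Psi^*$ converge there too. On this domain the derivative of $\Psi X\Psi^*$ is $\Psi L(t)\Psi^*=L$, and so
\beq\label{proj}
 X+tL=\Psi X\Psi^*\,.
\eq
The spectrum of $X+tL$ is thus $\mZ$, and its resolvent has the entries
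\beq\label{R}
 R_{jk}(u)=\big((u-X-tL)^{-1}\big)_{jk}=\sum_n\frac{\Psi_{jn}\Psi_{kn}^*}{u-n}\,.
\eq
For $M=1$ the matrix $\mM$ is the convolution with symbol $-\ve(k)$, so that $\Psi_{jn}=K_t(j-n)$. This identifies the matrix in (\ref{KG}):
\beq
 G(u)=(u-X-tY)^{-1}\,.
\eq
For general $M$, (\ref{sum}) and (\ref{cons}) give $\sum_{j,k}a^{(j)}\Psi_{jm}\Psi^*_{km}=\sum_j\Psi_{jm}a^{(m)}(t)=a^{(m)}(t)$. In other words,
\beq\label{ares}
 a^{(m)}(t)=\sum_{j,k}a^{(j)}\res_{u=m}R_{jk}(u)\,.
\eq

\subsection{Passing to the infinite chain}
Put $p_j=u-j$ with ${\rm Im}\,u\neq0$ in (\ref{Rfin}) and let $\La$ increase to $\mZ$. The truncations of $L$ and $Y$ are uniformly bounded and converge strongly. Hence $R^\La_{jk}\to R_{jk}(u)$ strongly and $G^\La_{jk}\to G_{jk}(u)$.

To dominate the sum let $w_j=1+|j|$ and $w={\rm diag}(w_j)$. From $XG=(u-tY)G-1$ we get $\|wG\|\leq\kappa:=1+(1+|u|+\pi|t|)\|G\|$. A principal minor of order $n$ of $wG$ is at most $\kappa^n$ in absolute value, so
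\beq\label{minor}
 |\det G_S(u)|\leq\kappa^{|S|}\prod_{j\in S}w_j^{-1}\,.
\eq
Here $\|G\|=1/{\rm dist}(u,\mZ)$. The same bound holds for $G^\La$, where $\|G^\La\|\leq1/|{\rm Im}\,u|$. In Appendix A we show that
\beq\label{count}
 \sum_{|\ga|=r}|Y_\ga|\prod_{j\in\ga}w_j^{-1}\leq\frac{C^r}{(r!)^{1/4}}\,,\qquad r\geq1\,,
\eq
where both endpoints are summed over as well. By dominated convergence,
\beq\label{Rinf}
 R_{jk}(u)=\sum_{\ga:\,j\to k}t^{|\ga|}L_\ga\det G_\ga(u)\,,\qquad\hbox{in particular}\quad R_{jj}(u)=G_{jj}(u)\,.
\eq
The series converges locally uniformly on $\mC\setminus\mZ$, so (\ref{Rinf}) extends to this set by continuity. Now integrate it over $|u-m|=1/2$ and substitute into (\ref{ares}). The terms with $r\geq1$ are absolutely summable by (\ref{minor}) and (\ref{count}). The terms with $r=0$ give $\sum_j|K_t(j-m)|^2a^{(j)}$, and $\sum_n|K_t(n)|^2=1$. This proves

\begin{predl}\label{pmain}
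Formula (\ref{main}) holds for all $M$, $a\in{\rm Mat}_M$, $m\in\mZ$ and $t\in\mR$. The sum of the norms of its terms is finite.
\end{predl}

\subsection{Example: short times}
At $t=0$ the residue in (\ref{main}) equals $\prod_{j\in\ga,\,j\neq m}(m-j)^{-1}$ if $m\in\ga$, and zero otherwise. To first order the paths $(m,k)$ and $(k,m)$ contribute
\beq
 \imath t\sum_{k\neq m}\frac{(a^{(k)}-a^{(m)})P_{mk}}{(m-k)^2}=\imath t\,[H,a^{(m)}]\,.
\eq
For $m=0$ the path $(0,j,k)$ has the leading coefficient $-t^2/\big(j^2k(k-j)\big)$. It agrees with the coefficient of $a^{(0)}P_{0j}P_{jk}$ in $-\frac{t^2}2[H,[H,a^{(0)}]]$, which is
\beq
 -\frac{t^2}{2}\Big(\frac1{j^2(k-j)^2}+\frac1{j^2k^2}-\frac1{k^2(k-j)^2}\Big)\,.
\eq

\section{Proof of rational identities}\label{sect4}

The scalar cancellations used here are known in the theory of gluon amplitudes as the ${\rm U}(1)$ decoupling and eikonal identities, see \cite{MP}.

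\begin{lemma}
Identities (\ref{I1}) and (\ref{I2}) hold.
\end{lemma}
\begin{proof}
Let $\ga=(l_1,\dots,l_n)$ with $n\geq2$. The operator $C_\ga=L_\ga/(l_1-l_n)$ is invariant under cyclic rotations of $\ga$, since both $P_\ga$ and $(l_2-l_1)\cdots(l_n-l_{n-1})(l_1-l_n)$ are. The sum of $l_1-l_n$ over the $n$ rotations is zero, which proves (\ref{I1}).

For (\ref{I2}) note that $P_\ga P_{l_nj}=P_{l_1j}P_\ga$. Therefore
\beq
 L_{jl_1}L_\ga L_{l_nj}=-\frac{l_1-l_n}{(l_1-j)(j-l_n)}\,C_\ga=\Big(\frac1{l_n-j}-\frac1{l_1-j}\Big)C_\ga\,,
\eq
and the sum over rotations again vanishes. The case $n=1$ is $L_{jl}L_{lj}=(j-l)^{-2}$.
\end{proof}

The transverse correlation function will require one more pair of identities.

\begin{lemma}
For $n\notin S$,
\beq\label{I3}
 \sum_{\ga\in\Ord(S)}Y_{(\ga,n)}=\prod_{j\in S}\frac{\imath}{n-j}\,,\qquad
 \sum_{\ga\in\Ord(S)}Y_{(n,\ga)}=\prod_{j\in S}\frac{\imath}{j-n}\,.
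\eq
\end{lemma}
\begin{proof}
Group the terms of the first sum by the last site $l$ of $\ga$. By induction the sum equals $\sum_{l\in S}\frac{\imath}{n-l}\prod_{j\in S,\,j\neq l}\frac{\imath}{l-j}$. This is the partial fraction expansion in $n$ of the right hand side. Reversing the paths gives the second identity.
\end{proof}

\section{Correlation functions}\label{sect5}

Consider a product state with one-site density matrices $\rho_j$. Then
\beq\label{trace}
 \langle a^{(j_0)}P_\ga\rangle=\tr(a\rho_{j_r}\cdots\rho_{j_1}\rho_{j_0})\prod_{j\notin\ga}\tr\rho_j\,.
\eq
This is immediate for matrices $\rho_j$ of rank one, and follows for arbitrary matrices by linearity. We keep the last product because inserting $b^{(n)}$ on the right amounts to replacing $\rho_n$ by $b\rho_n$.

\subsection{Classical initial states and longitudinal correlations}
Suppose that $b$ and all the $\rho_j$ commute with each other. Then (\ref{trace}), with or without $b^{(n)}$, does not depend on the order of the sites of $\ga$. Neither does $\det G_\ga$. By (\ref{I1}) for $Y$, all terms of (\ref{main}) with $r\geq1$ cancel, and we arrive at

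\begin{predl}\label{plong}
If the matrices $b$ and $\rho_j$, $j\in\mZ$, commute pairwise, then for any $a$
\beq\label{long}
 \langle a^{(m)}(t)\,b^{(n)}\rangle=\sum_j|K_t(m-j)|^2\,\langle a^{(j)}b^{(n)}\rangle\,.
\eq
In particular, $\langle a^{(m)}(t)\rangle=\sum_j|K_t(m-j)|^2\langle a^{(j)}\rangle$.
\end{predl}

The kernel has an elementary Fourier transform. On each of the intervals $[0,2\pi-q]$ and $[2\pi-q,2\pi]$ the function $\ve(k+q)-\ve(k)$ is linear in $k$ and runs between $\ve(q)$ and $-\ve(q)$. Hence
\beq\label{sinc}
 \sum_ne^{-\imath qn}|K_t(n)|^2=\int_0^{2\pi}\frac{dk}{2\pi}\,e^{-\imath t(\ve(k+q)-\ve(k))}=\frac{\sin(t\ve(q))}{t\ve(q)}\,.
\eq
For the N\'eel state, with $M=2$, this gives
\beq\label{neel}
 \langle\sigma_3^{(m)}(t)\rangle=(-1)^m\,\frac{\sin(\pi^2t/2)}{\pi^2t/2}\,.
\eq
Putting $q=x/t$ in (\ref{sinc}), we also see that the law of $n/t$ under the weights $|K_t(n)|^2$ tends to the uniform law on $[-\pi,\pi]$ as $t\to\infty$. Thus a collinear domain wall of any height spreads into a linear profile. For weak walls this confirms the infinite temperature prediction of \cite{BH}.

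\subsection{Transverse correlations}
Now let every site carry the same matrix ${\rm diag}(\nu_1,\dots,\nu_M)$. This is the infinite temperature state with arbitrary chemical potentials. Take $a=e_{\al\be}$ and $b=e_{\be\al}$ with $\al\neq\be$, put $n=0$, and denote
\beq
 \mu=\nu_\al-\nu_\be\,,\qquad\la=\imath t\mu\,.
\eq
Since $\tr(b\rho_0)=0$, only paths through $0$ contribute. By (\ref{trace}), the site $0$ and each site before it give a factor $\nu_\al$, and each site after it gives $\nu_\be$. We sum over the orderings of these two groups by (\ref{I3}), and then over the ways to split the sites into two groups. The result is
\beq\label{F}
 \langle e_{\al\be}^{(m)}(t)\,e_{\be\al}^{(0)}\rangle=\nu_\al\res_{u=m}F(u)\,,\qquad
 F(u)=\sum_{S\ni0}\det G_S(u)\prod_{j\in S,\,j\neq0}\frac{\la}{-j}\,.
\eq

\paragraph{Reduction to a monodromy matrix.} The operators $(z-X)^{-1}$ and $G(u)$ are Hilbert-Schmidt, so the Fredholm determinant
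\beq\label{E}
 E(z,u)=\det\big(1+\la(z-X)^{-1}G(u)\big)=\sum_S\det G_S(u)\prod_{j\in S}\frac{\la}{z-j}
\eq
is defined for $z,u\notin\mZ$. Its residue at $z=0$ is $\la F(u)$. Let $\mT=T(2\pi)$, where
\beq\label{ode}
 \imath\,T'(k)=A(k)T(k)\,,\qquad T(0)=1\,,\qquad A(k)=\begin{pmatrix}z&\la\\-1&u-t(k-\pi)\end{pmatrix}.
\eq
In Appendix B we prove that
\beq\label{hill}
 E(z,u)=\frac{\det(1-\mT)}{(1-e^{-2\pi\imath z})(1-e^{-2\pi\imath u})}\,.
\eq
At $z=0$, $u=m$ we have $\det\mT=1$, and therefore $\la\res_{u=m}F=(\tr\mT-2)/4\pi^2$. Expand $\mT$ in the off-diagonal part of $A$. The terms of order zero cancel the $2$, and we get
\beq\label{arcs}
 \res_{u=m}F=\frac1{4\pi^2}\sum_{n\geq1}\la^{n-1}\!\!\int\limits_{0<k_1<\dots<k_{2n}<2\pi}\!\!\big(e^{\Phi(U)}+e^{\Phi(U^c)}\big)\,dk_1\cdots dk_{2n}\,.
\eq
Here $U=\bigcup_{i=1}^n[k_{2i-1},k_{2i}]$, the set $U^c$ is its complement in $[0,2\pi]$, and
\beq
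 \Phi(U)=-\imath m|U|+\imath t\int_U(k-\pi)\,dk\,.
\eq
The case $\la=0$ follows by continuity.

\paragraph{Summation of the series.} Put $q=|U|$ and $q'=2\pi-q$, so that $qq'=2\ve(q)$. Let $qx_i$ be the total length of the first $i$ intervals of $U$, so $0=x_0<x_1<\dots<x_n=1$. Let $q'h_0,\dots,q'h_n$ be the lengths of the intervals of $U^c$, so $\sum h_i=1$. Then
\beq
\begin{gathered}
 dk_1\cdots dk_{2n}=q^{n-1}q'^{\,n}\,dq\,dx\,dh\,,\qquad dx=dx_1\cdots dx_{n-1}\,,\quad dh=dh_1\cdots dh_n\,,\\
 \int_U(k-\pi)\,dk=\frac{q^2}2-\pi q+qq'\sum_ih_i(1-x_i)=\ve(q)\Big(1-2\sum_ih_ix_i\Big)\,.
\end{gathered}
\eq
The substitution $x_i\to1-x_{n-i}$, $h_i\to h_{n-i}$ preserves the measure and reverses the sign of the last bracket. Also $e^{\Phi(U^c)}=e^{-\Phi(U)}$. After exchanging $q$ and $q'$, the second term of (\ref{arcs}) therefore has the same integrand as the first, with the weight $q^nq'^{\,n-1}$. The two weights add up to $2\pi(2\ve(q))^{n-1}$. Hence
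\beq\label{phi}
 \res_{u=m}F=\int_0^{2\pi}\frac{dq}{2\pi}\,e^{-\imath qm}\varphi(t\ve(q))\,,\qquad
 \varphi(s)=e^{-\imath s}\sum_{n\geq1}(2\imath s\mu)^{n-1}\int e^{2\imath s\sum h_ix_i}\,dx\,dh\,.
\eq
The Hermite-Genocchi formula for divided differences reads
\beq
 (2\imath s)^n\int e^{2\imath s\sum h_ix_i}\,dh=\oint_{|\zeta|=2}\frac{d\zeta}{2\pi\imath}\,\frac{e^{2\imath s\zeta}}{\prod_{i=0}^n(\zeta-x_i)}\,.
\eq
The integral of $\prod_{i=1}^{n-1}(\zeta-x_i)^{-1}$ over the ordered variables $x$ is $\ell^{n-1}/(n-1)!$, where $\ell=-\log(1-1/\zeta)$. We sum over $n$ and integrate by parts, using $d\ell/d\zeta=-1/(\zeta(\zeta-1))$. For $s\mu\neq0$ this gives
\beq
 \varphi(s)=\frac{e^{-\imath s}}{2\imath s}\oint\frac{d\zeta}{2\pi\imath}\,\frac{e^{2\imath s\zeta+\mu\ell}}{\zeta(\zeta-1)}
 =\frac{e^{-\imath s}}{\mu}\oint\frac{d\zeta}{2\pi\imath}\,e^{2\imath s\zeta}\Big(1-\frac1\zeta\Big)^{-\mu}
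 =e^{-\imath s}\sum_{n\geq0}\frac{(1+\mu)_n\,(2\imath s)^n}{n!\,(n+1)!}\,.
\eq
The final expression is valid for all $s$ and $\mu$ by continuity. Since $\ve$ is even, we have proved

\begin{predl}\label{ptrans}
For $\al\neq\be$ and $\mu=\nu_\al-\nu_\be$,
\beq\label{trans}
 \langle e_{\al\be}^{(m)}(t)\,e_{\be\al}^{(0)}\rangle=\nu_\al\int_0^{2\pi}\frac{dq}{2\pi}\,e^{\imath qm-\imath t\ve(q)}\,{}_1F_1\big(1+\mu;2;2\imath t\ve(q)\big)\,.
\eq
\end{predl}

For $\nu_\al=1$ the right hand side is $\overline{K_t(m)}$, as it must be for a single magnon. For $\mu=0$ it agrees with (\ref{long}).

\subsection{Dynamical structure factors}
Define $S_{a,b}$ by
\beq
 \langle a^{(m)}(t)\,b^{(0)}\rangle-\langle a\rangle\langle b\rangle=\int_0^{2\pi}\frac{dq}{2\pi}\int_\mR d\om\,e^{\imath qm-\imath\om t}S_{a,b}(q,\om)\,.
\eq
In the infinite temperature state, (\ref{long}) and (\ref{sinc}) give for diagonal $b$
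\beq\label{Szz}
 S_{a,b}(q,\om)=\frac{\langle ab\rangle-\langle a\rangle\langle b\rangle}{2\ve(q)}\,,\qquad|\om|<\ve(q)\,.
\eq
For $|\mu|<1$, Euler's integral ${}_1F_1(1+\mu;2;y)=\frac{\sin\pi\mu}{\pi\mu}\int_0^1e^{yx}x^\mu(1-x)^{-\mu}dx$ turns (\ref{trans}) into
\beq\label{Spm}
 S_{e_{\al\be},e_{\be\al}}(q,\om)=\frac{\nu_\al}{2\ve(q)}\,\frac{\sin\pi\mu}{\pi\mu}\left(\frac{\ve(q)-\om}{\ve(q)+\om}\right)^{\mu},\qquad|\om|<\ve(q)\,.
\eq
Both vanish for $|\om|>\ve(q)$. All other pairs of matrix units give zero by conservation of weights. The exponents in (\ref{Spm}) vary continuously with the magnetization. So the interaction, which cancels out of (\ref{Szz}), is visible in the transverse channel.

\section{Results valid at all temperatures}\label{sect6}

\subsection{Frequency cutoff}
Denote $\Omega=\{(q,\om):|\om|\leq\ve(q)\}\subset(\mR/2\pi\mZ)\times\mR$. For a smooth compactly supported function $\chi(q,\om)$ consider the norm convergent expression
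\beq
 a[\chi]=\sum_m\int_\mR\hat\chi(m,t)\,a^{(m)}(t)\,dt\,,\qquad\hat\chi(m,t)=\int\frac{dq\,d\om}{4\pi^2}\,e^{-\imath qm+\imath\om t}\chi(q,\om)\,.
\eq
In the state $\Tr$ all $\rho_j$ are scalar, so (\ref{long}) and (\ref{Szz}) hold for every $b$. For traceless $a$ they give
\beq
 \Tr\big(a[\chi]\,a[\chi]^*\big)=\frac{\tr(aa^*)}{M}\int_\Omega\frac{dq\,d\om}{2\pi}\,\frac{|\chi(q,\om)|^2}{2\ve(q)}\,.
\eq
For $a=1$ we have $a[\chi]=\chi(0,0)$. Since $\Tr$ is faithful, the infinite temperature computation yields an operator identity:

\begin{predl}\label{pcut}
If $\chi$ vanishes on $\Omega$, then $a[\chi]=0$. Consequently, for every state and every $B\in\mA$, the Fourier transform of $\langle a^{(m)}(t)B\rangle$ in $m$ and $t$ is supported in $\Omega$.
\end{predl}

In particular, the bounded function $t\mapsto a^{(0)}(t)$ has no frequencies beyond $\max\ve=\pi^2/2$. Bernstein's inequality then gives $\|\delta^na^{(0)}\|\leq(\pi^2/2)^n\|a\|$ for all $n$.

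\subsection{Light cone}
Here we estimate $[a^{(m)}(t),b^{(0)}]$ for $\|a\|=\|b\|=1$. The idea is to remove the site $0$ from the Lax matrix.

\paragraph{Removing one site.} Using (\ref{sum}) and (\ref{R}), introduce
\beq\label{fg}
 g(u)=\sum_kR_{0k}(u)=\sum_n\frac{\Psi_{0n}}{u-n}\,,\qquad f(u)=\sum_jR_{j0}(u)=g(\bar u)^*\,.
\eq
These sums converge absolutely by (\ref{minor})--(\ref{Rinf}). We claim that
\beq\label{unit}
 \|\Psi_{0n}\|=|K_t(n)|\,,\qquad f(u)g(u)=\sum_n\frac{|K_t(n)|^2}{(u-n)^2}\,.
\eq
The first relation follows by taking the residue of $R_{00}=G_{00}$. For the second, (\ref{Rfin}) and (\ref{I1}) give $\sum_{j,k}R^\La_{jk}=\sum_jG^\La_{jj}$ for generic $p$. Differentiation in $p_0$ gives $(\sum_jR^\La_{j0})(\sum_kR^\La_{0k})=((G^\La)^2)_{00}$. It remains to put $p_j=u-j$ and take the limit as in (\ref{Rinf}).

For ${\rm Im}\,u\neq0$ consider the Schur complement $R'_{jk}=R_{jk}-R_{j0}G_{00}^{-1}R_{0k}$. It vanishes if $j=0$ or $k=0$. On the other indices it is the resolvent of $X+tL$ with the row and column $0$ deleted. The entries of that matrix do not act on the site $0$, so every $a^{(j)}R'_{jk}$ commutes with $b^{(0)}$. By (\ref{move}) and (\ref{Rinf}) we also have $\sum_ja^{(j)}R_{j0}=f\,a^{(0)}$. Comparing with (\ref{ares}), we conclude that $a^{(m)}(t)-J$ commutes with $b^{(0)}$, where
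\beq\label{J}
 J=\oint_{|u-m|=1/2}\frac{du}{2\pi\imath}\,\frac{f(u)\,a^{(0)}g(u)}{G_{00}(u)}\,,
\eq
provided that $G_{00}\neq0$ on the contour.

\paragraph{Estimates.} Fix $v>\pi$ and let $|m|\geq v|t|$. Below, $c$, $C$ and $m_0$ are positive constants depending only on $v$. For $0<|m|\leq m_0$ the commutator is at most $C|t|$, because $\|\delta a^{(m)}\|\leq C$. By reflection symmetry we may thus assume $m>m_0$, with $m_0$ large. In Appendix A we show that
\beq\label{Kb}
 |K_t(n)|\leq\frac{2|t|}{n^2-\pi^2t^2}\,,\qquad|n|>\pi|t|\,.
\eq
Put $\theta=(1+\pi/v)/2<1$. Call $n$ {\em inner} if $|n|<\theta m$, and {\em outer} otherwise. For outer $n$, (\ref{Kb}) gives $|K_t(n)|\leq C|t|/n^2\leq C/m$. The sum of $|K_t(n)|^2$ over outer $n$ is at most $C/m$. In particular,
\beq
 \eta:=|K_t(m)|\leq C|t|/m^2\leq C/m\,.
\eq
Let $\tilde f$, $\tilde g$, $\tilde G$ be $f$, $g$, $G_{00}$ with the pole term at $u=m$ removed. They are holomorphic near the disc $|u-m|\leq1/2$. On this disc, $|u-n|\geq cm$ and ${\rm Re}\,(u-n)^{-1}\geq c/m$ for inner $n$.

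Splitting the sums into inner and outer parts and using (\ref{unit}), we find
\beq
 \|g(m+\tfrac12)\|^2=\sum_n\frac{|K_t(n)|^2}{(m+\frac12-n)^2}\leq\frac C{m^2}\,,\qquad
 \|\tilde g'(u)\|\leq\sum_{n\neq m}\frac{|K_t(n)|}{|u-n|^2}\leq\frac Cm\,.
\eq
Hence $\|\tilde f\|,\|\tilde g\|\leq C/m$ on the disc. The inner terms contribute at least $c/m$ to ${\rm Re}\,\tilde G$. By the Cauchy-Schwarz inequality the outer terms contribute at most $C(\sum_{\rm outer}|K_t(n)|^4)^{1/2}\leq Cm^{-3/2}$ in absolute value. For large $m_0$ we therefore have $|\tilde G|\geq c/m$ on the disc and $|G_{00}|\geq c/m$ on its boundary.

The integral of $\tilde fa^{(0)}\tilde g/\tilde G$ over the boundary is zero. Subtract it from (\ref{J}). The new integrand is
\beq
 \frac{fa^{(0)}g-\tilde fa^{(0)}\tilde g}{G_{00}}+\tilde fa^{(0)}\tilde g\,\frac{\tilde G-G_{00}}{G_{00}\,\tilde G}\,,
\eq
and its norm is at most $Cm(\eta/m+\eta^2)+C\eta^2\leq C\eta$. So $\|J\|\leq C|t|/m^2$.

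\paragraph{Sharpness.} Let $M\geq2$. The expectation of $[e_{12}^{(m)}(t),e_{21}^{(0)}]$ in the state with $\nu_1=1$ is $\overline{K_t(m)}$. For $0<v<\pi$ the limit law found after (\ref{neel}) gives $\sum_{|m|\geq vt}|K_t(m)|^2\to1-v/\pi>0$. A bound $Ct/m^2$ would make this sum $O(1/t)$. Altogether we have

\begin{predl}\label{pcone}
For every $v>\pi$ there is a constant $C_v$, independent of $M$, such that
\beq\label{cone}
 \|[a^{(m)}(t),b^{(0)}]\|\leq C_v\,\|a\|\,\|b\|\,\frac{|t|}{m^2}\qquad\hbox{for}\quad|m|\geq v|t|\,,\ m\neq0\,.
\eq
For $M\geq2$ and $0<v<\pi$ no such constant exists.
\end{predl}

\section{Limit from trigonometric and elliptic chains}\label{sect7}

Label the sites of a ring by $-N/2<j\leq N/2$ and consider
\beq\label{HN}
 H_N=\frac1{N^2}\sum_{j<k}h_{jk}\Big(\frac{j-k}{N}\Big)\,.
\eq
Here $h(z)$, for real $z\notin\mZ$, is a Hermitian operator on $\mC^M\otimes\mC^M$ such that
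\beq\label{hyp}
 \|h(z)\|\leq\frac{C}{{\rm dist}(z,\mZ)^2}\,,\qquad\lim_{z\to0}z^2h(z)=P_{12}+{\rm const}\,.
\eq
These conditions hold for the Haldane-Shastry ring, $h=\pi^2P_{12}/\sin^2\pi z$. They also hold for the Inozemtsev chain, $h=\wp(z)P_{12}$, with fixed periods $1$ and $\tau\in\imath\mR_{>0}$. A third example is the non-relativistic limit of the ${\rm GL}_2$ chain of \cite[Section 7]{MZ}, that is, the XYZ chain of \cite{SeZ}. Up to sign and a scalar term it is given by
\beq\label{xyz}
 h(z)=-\frac12\sum_{a=1}^3\phi_a'(z)\,\sigma_a\otimes\sigma_a\,,\qquad\phi_a(z)=\sqrt{\wp(z)-\wp(\om_a)}=\frac1z+O(z)\,,
\eq
where $\om_a$ are the half-periods. Its XXZ degeneration $\tau\to\imath\infty$ satisfies (\ref{hyp}) as well.

Fix $j$. For large $N$ we have $N\,{\rm dist}((j-k)/N,\mZ)\geq|j-k|/2$ for all sites $k$ of the ring. By (\ref{hyp}) and dominated convergence, $\imath[H_N,A]\to\delta A$ for every local $A$. Local operators form a core for the generator. By the Trotter-Kato theorem \cite[Theorem 3.1.28]{BR}, convergence of the generators of isometry groups on a core implies strong convergence of the groups. This gives

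\begin{predl}\label{plim}
Under conditions (\ref{hyp}), $e^{\imath tH_N}Ae^{-\imath tH_N}\to A(t)$ in norm as $N\to\infty$, for every $A\in\mA$ and $t\in\mR$.
\end{predl}

\section{Conclusion}

We have integrated the quantum equations of motion of the chain (\ref{ham}) for arbitrary rank. The outcome of Sections \ref{sect3}, \ref{sect4} and \ref{sect7} is

\begin{theor}
For every $a\in{\rm Mat}_M$, $m\in\mZ$ and $t\in\mR$, the evolved spin $a^{(m)}(t)$ is given by the absolutely convergent series (\ref{main}). The same series is the norm limit as $N\to\infty$ of the evolved spin on every ring (\ref{HN})--(\ref{hyp}), including the elliptic XYZ ring (\ref{xyz}).
\end{theor}

Since one-site operators generate $\mA$, this determines the evolution of all observables. Section \ref{sect5} gives

\begin{theor}
In every product state with commuting density matrices, in particular for every classical spin configuration,
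$$\langle a^{(m)}(t)\rangle=\sum_j|K_t(m-j)|^2\langle a^{(j)}\rangle\,.$$
At infinite temperature with arbitrary chemical potentials, the dynamical two-point functions of spins are given by (\ref{long}) and (\ref{trans}). The structure factors are (\ref{Szz}) and (\ref{Spm}).
\end{theor}

The results of Section \ref{sect6} do not refer to a particular state.

\begin{theor}
In every state, and so at every temperature, the Fourier transform of $\langle a^{(m)}(t)\,b^{(0)}\rangle$ is supported in $|\om|\leq q(2\pi-q)/2$. Commutators of spins satisfy (\ref{cone}) for every $v>\pi$. For $M\geq2$ neither the frequency region nor the velocity can be reduced.
\end{theor}

At finite temperature, (\ref{main}) reduces dynamical correlation functions to static expectation values of cycles with spin insertions. We have not evaluated these, so the line shape inside $\Omega$ for $0<T<\infty$ is not determined here. Rings of finite length and the q-deformed chains of \cite{MZ} at nonzero deformation parameter are also outside the scope of the theorems.

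\section{Appendix}

\subsection{A: Two estimates}
\def\theequation{A.\arabic{equation}}
\setcounter{equation}{0}

\paragraph{Proof of (\ref{count}).} For distinct integers $j$, the $i$-th smallest of the weights $w_j$ is at least $i/2$. Hence for $|\ga|=r$
\beq\label{A1}
 \prod_{j\in\ga}w_j^{-1/4}\leq\Big(\frac{2^{r+1}}{(r+1)!}\Big)^{1/4}.
\eq
Splitting the next sum into $|k|\leq|j|/2$, $|j|/2<|k|\leq2|j|$ and $|k|>2|j|$, we get
\beq\label{A2}
 \sum_{k\neq j}\frac{w_k^{-3/4}}{|j-k|}\leq Cw_j^{-3/4}(1+\log w_j)\leq C'w_j^{-1/2}\,.
\eq
Extract (\ref{A1}) from the left hand side of (\ref{count}), and then require only that consecutive sites differ. By (\ref{A2}), each of the sums over $j_r,\dots,j_2$ costs a constant factor. The sum over $j_1$ gives $C'w_{j_0}^{-1/2}$. What remains is $\sum_{j_0}w_{j_0}^{-5/4}<\infty$.

\paragraph{Proof of (\ref{Kb}).} The phase $\psi(k)=nk-t\ve(k)$ has the derivative $\psi'=n+t(k-\pi)$. For $|n|>\pi|t|$ the function $1/\psi'$ is smooth and monotone on $[0,2\pi]$. Moreover, $e^{\imath\psi}=1$ at both endpoints. Integrate by parts once. The boundary term and the remaining integral are each bounded by
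\beq
 \Big|\frac1{n+\pi t}-\frac1{n-\pi t}\Big|=\frac{2\pi|t|}{n^2-\pi^2t^2}\,.
\eq
Adding them and dividing by $2\pi$ gives (\ref{Kb}).

\subsection{B: The Fredholm determinant}
\def\theequation{B.\arabic{equation}}
\setcounter{equation}{0}

Formula (\ref{hill}) is an instance of the classical relation between Fredholm determinants and monodromy matrices, cf.\ \cite{GM}. We give a direct proof. Fix $z,u\notin\mZ$ and take $\la$ small. Put $G^0=(z-X)^{-1}$. By (\ref{four}),
\beq
 D=\begin{pmatrix}z-X&\la\\-1&u-X-tY\end{pmatrix}=A(k)-\imath\p_k
\eq
with periodic boundary conditions. The $(2,1)$ block of $D^{-1}$ is the trace class operator $G(1+\la G^0G)^{-1}G^0$, and its trace is $\p_\la\log E$.

On the other hand, variation of constants shows that $D^{-1}$ has the kernel
\beq
 \imath\,T(k)\Big((1-\mT)^{-1}\mT+\Theta(k-k')\Big)T(k')^{-1}\,,
\eq
where $\Theta$ is the Heaviside function. The jump at $k=k'$ is a scalar matrix, so the $(2,1)$ entry is continuous on $[0,2\pi]^2$. The trace of a trace class operator with a continuous kernel is the integral of the kernel over the diagonal \cite[Theorem 3.9]{Si}. From (\ref{ode}) we have $\p_\la\mT=-\imath\mT\int_0^{2\pi}T^{-1}e_{12}T\,dk$. Therefore
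\beq
 \p_\la\log E=\imath\int_0^{2\pi}\tr\Big((1-\mT)^{-1}\mT\,T(k)^{-1}e_{12}T(k)\Big)dk=\p_\la\log\det(1-\mT)\,.
\eq
At $\la=0$ we have $E=1$, and $\mT$ is triangular with the diagonal entries $e^{-2\pi\imath z}$ and $e^{-2\pi\imath u}$. This proves (\ref{hill}) for small $\la$. Both sides are entire in $\la$, so it holds for all $\la$.

\end{document}
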